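\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{The Transition Index for Continuity of the Lyapunov Exponent in Gevrey Quasi-Periodic Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every irrational frequency $\omega$ we find the Gevrey index at which the Lyapunov exponent of quasi-periodic $SL(2,\R)$-cocycles stops being continuous. It equals $1+\sigma(\omega)$, where $\sigma(\omega)\in[0,1]$ is given explicitly by the continued fraction of $\omega$. Above this index we construct Schr\"odinger cocycles with positive exponent that are limits of Schr\"odinger cocycles with zero exponent. In particular, $C^\infty$ discontinuity occurs for all irrational frequencies. For almost every frequency we also settle the endpoint: continuity holds in $G^s$ if and only if $s\le2$.
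\end{abstract}

\section{Introduction and Results}

Let $\T=\R/\Z$, let $\omega$ be irrational with convergents $p_n/q_n$, and let $A:\T\to SL(2,\R)$ be continuous. The Lyapunov exponent of the cocycle $(\omega,A)$ is
$$L(A)=\lim_{n\to\infty}\frac1n\int_\T\log\|A^n(x)\|\,dx,\qquad A^n(x)=A(x+(n-1)\omega)\cdots A(x).$$
It is upper semi-continuous in the $C^0$ topology. A potential $V:\T\to\R$ defines the Schr\"odinger cocycle $S_V=\left(\begin{smallmatrix}V&-1\\1&0\end{smallmatrix}\right)$. For $s>1$ and $\rho>0$, the Gevrey space $G^s_\rho$ is given by the norm
$$\|f\|_{s,\rho}=\sup_x\sum_{k\ge0}|f^{(k)}(x)|\,\rho^k/k!^s .$$

For every irrational $\omega$, $L$ is continuous on analytic cocycles \cite{BJ,JKS} and discontinuous on $C^0$ cocycles \cite{F,Bo}. Wang and You \cite{WY1} constructed points of discontinuity in $C^l$, $l\le\infty$, for $\omega$ of bounded type, and expressed the belief that such examples exist for all frequencies. In \cite{WY2} they made the exponents of the approximating cocycles zero. Ge, Wang, You and Zhao \cite{GWYZ} obtained discontinuity in $G^s$, $s>2$, again for bounded type.

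Liang, Tao and You \cite{LTY} weakened the arithmetic assumption. They obtained examples in $G^s$, $s>1+\tau$, if $q_{n+1}\le Cq_n^\tau$; in $C^\infty$ if $\log q_{n+1}\le Cq_n^\eta$ with $\eta<1$; and in $C^l$, $l<\infty$, if $\beta(\omega):=\limsup q_n^{-1}\log q_{n+1}$ is finite. In the first of these ranges, Xu and Zhang \cite{XZ} found discontinuity in the energy for a fixed potential.

In the other direction, continuity in $G^s$, $s<2$, was proved for Diophantine frequencies by Klein \cite{K} and by Cheng, Ge, You and Zhou \cite{CGYZ}. X.~Wang \cite{W} extended it to $\log q_{n+1}\le Cq_n^\eta$ with $s+\eta<2$. These works leave open the index $s=2$, the range $2<s\le1+\tau$, and a large part of the Liouville case.

Define
$$\beta_n=\sup_{m\ge n}\frac{\log q_{m+1}}{q_m}\in(0,\infty],\qquad
\sigma(\omega)=\max\Big\{0,\ \limsup_{n\to\infty}\frac{\log(1/\beta_n)}{\log q_n}\Big\}.$$
Since $\beta_n\ge1/q_n$ for large $n$, we have $0\le\sigma(\omega)\le1$.

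\begin{Theorem}\label{T1}
Let $\omega$ be any irrational number and let $s>1+\sigma(\omega)$. There are potentials $V,\tilde V_n\in\bigcap_\rho G^s_\rho$ such that $\|\tilde V_n-V\|_{s,\rho}\to0$ for every $\rho$, and
$$L(S_V)>0,\qquad L(S_{\tilde V_n})=0\quad\text{for all }n.$$
In particular, for every irrational $\omega$, $L$ is discontinuous in $G^s_\rho$ for all $s>2$, and in $C^l$ for all $l\le\infty$.
\end{Theorem}

\begin{Theorem}\label{T2}
Let $1<s\le2$ and suppose that
\begin{equation}\label{cond}
\liminf_{n\to\infty}\ q_n^{s-1}\sup_{m\ge n}\frac{\log(q_{m+1}/q_m)}{q_m}<\infty .
\end{equation}
Then $L$ is continuous on $G^s_\rho(\T,SL(2,\R))$ for every $\rho>0$. Condition \eqref{cond} holds whenever $s<1+\sigma(\omega)$. For $s=2$ it holds for all $\omega$ of bounded type and for almost every $\omega$.
\end{Theorem}

\begin{Remark}
The transition index $1+\sigma(\omega)$ equals $2$ for every Diophantine $\omega$. It equals $2-\eta$ if $\log q_{n+1}\asymp q_n^\eta$ with $0<\eta<1$, so the condition of \cite{W} is optimal for the class considered there, up to the endpoint. It equals $1$ if $\beta(\omega)>0$; for such frequencies, continuity fails in every non-analytic Gevrey class.
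\end{Remark}

\begin{Remark}
Problems 1--3 of \cite{LTY} ask whether continuity holds for $s<2$ and all frequencies, for $s<1+\tau$ and Diophantine frequencies, and in $C^l$ when $\beta(\omega)=\infty$. Theorem \ref{T1} answers all three in the negative.
\end{Remark}

\begin{Remark}
We do not decide the endpoint $s=1+\sigma(\omega)$ when \eqref{cond} fails there. Our examples vary the potential, so they do not contain the result of \cite{XZ} on the energy.
\end{Remark}

\noindent{\it Outline of the proofs.}
As in \cite{WY1,WY2}, which build on Young \cite{Y}, we make the stable and unstable directions approach each other on shrinking intervals, and then obtain the approximants by closing the remaining angle. When $q_{n+1}\gg q_n$, an orbit visits the critical interval many times in a row. Earlier constructions avoid the resulting resonance; we use it.

For $s>2$ we prescribe an exact solution along the whole sequence of visits (Sections 3 and 4). It comes from an interpolation of logarithms, a device also used in \cite{XZ}.

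For $s<2$, perturbations on intervals of length $1/q_n$ are too large in norm. We use instead a trigonometric polynomial with zeros of high order, and show that its renormalization, in the sense of \cite{AK}, is almost a constant matrix of small trace. This allows the step to be repeated (Section 5 and the Appendix). The Appendix combines multi-scale elimination \cite{FS} with counterterms in the spirit of \cite{P}.

Theorem \ref{T2} uses the truncation of \cite{K} and the Avalanche Principle \cite{GS,BJ}. Following the viewpoint of \cite{A}, we keep track of the slope of the exponent in the imaginary direction, and show that it stays bounded through all scales.

\medskip
If $s'<s$, then $G^{s'}_{\rho'}$ embeds continuously in $G^s_\rho$ for all $\rho,\rho'$. So in Theorem \ref{T1} it suffices to obtain convergence for one radius, and to treat the cases $s>2$ and $1+\sigma(\omega)<s<2$. We write $\|\cdot\|_s=\|\cdot\|_{s,1}$. The letters $c,C$ denote positive constants independent of the scale.

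\section{Some properties of Gevrey norms and cocycles}

Put $\delta_n=q_n\omega-p_n$. The signs of $\delta_n$ alternate, $q_{n+1}|\delta_n|+q_n|\delta_{n+1}|=1$, and
\begin{equation}\label{cf}
\frac1{2q_{n+1}}<|\delta_n|<\frac1{q_{n+1}},\qquad \|k\omega\|_\T\ge\frac1{2q_n}\quad(0<|k|<q_n).
\end{equation}
Every $\gamma\in\Z+\omega\Z$ has the form $i\delta_{n+1}+j\delta_n$. Then $\gamma\equiv k\omega$ mod $1$ with $k=iq_{n+1}+jq_n$, and
\begin{equation}\label{clock}
k\delta_n-q_n\gamma=i\operatorname{sgn}\delta_n .
\end{equation}
We write out arguments for $\delta_n>0$. The other case follows by the reflection $(x,\omega)\mapsto(-x,-\omega)$.

Fix $1<\nu<\min\{s,2\}$. For scalar or matrix functions and $0<R\le1$, set
$$[f]_R(x)=\sum_{k\ge1}|f^{(k)}(x)|R^k/k!^\nu,\qquad |f|_R=|f|+[f]_R,\qquad \|f\|_R=\sup_x|f|_R(x).$$
We use the following elementary facts.
\begin{itemize}
\item $|fg|_R\le|f|_R|g|_R$, and $[f]_{R'}\le(R'/R)[f]_R$ for $R'\le R$. For real $f$, $|e^f|_R\le e^{f+[f]_R}$.
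\item If $f$ is holomorphic and bounded by $M$ on the disc of radius $2R$ about $x$, then $|f|_R(x)\le2M$.
\item On any interval of length $\ell$ there is a monotone step function $\chi$, going from $0$ to $1$, with $[\chi]_R\le CR/\ell$ for $R\le\ell$. All cutoffs below are built from these.
\end{itemize}
Maximizing $R^{-k}k!^{\nu-s}$ over $k$ gives
\begin{equation}\label{conv}
\|f\|_s\le\|f\|_R\exp\big(CR^{-1/(s-\nu)}\big).
\end{equation}

\begin{Lemma}\label{per}
If $f$ is $\delta$-periodic and $0<\delta\le R$, then $\|f-f(0)\|_{R/8}\le Ce^{-c(R/\delta)^{1/\nu}}\|f\|_R$.
\end{Lemma}
\begin{proof}
Take $f$ real and scalar. Each derivative of $g=f-f(0)$ vanishes somewhere in every period, so $\sup|g^{(k)}|\le\delta^l\sup|f^{(k+l)}|$ for $l\ge1$. Since $(k+l)!^\nu\le4^{k+l}k!^\nu l!^\nu$, we get $\|g\|_{R/8}\le2(4\delta/R)^l\,l!^\nu\|f\|_R$. Now optimize in $l$.
\end{proof}

Write $a_{[k]}(x)=\sum_{0\le j<k}a(x+j\omega)$ and $D_a=\diag(e^a,e^{-a})$.

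\begin{Lemma}\label{diag}
Let $q$ be large and $\eta\le10^{-4}$. Suppose that $\|a_{[k]}-k\|_R\le\eta(k+q)$ for all $k\ge1$, that $\det(I+Z)=1$, and that $\|Z\|_R\le e^{-q/100}$. Then there are $P:\T\to SL(2,\R)$ and $\tilde a$ with
$$P(x+\omega)^{-1}D_a(I+Z)P(x)=D_{\tilde a},\qquad \|P-I\|_R,\ \|\tilde a-a\|_R\le e^{-q/200}.$$
\end{Lemma}
\begin{proof}
The direction $(1,m)$ is invariant if
$$m(x+\omega)=e^{-2a}\frac{Z_{21}+(1+Z_{22})m}{1+Z_{11}+Z_{12}m}.$$
The operator $m\mapsto m(\cdot+\omega)-e^{-2a}m$ has an inverse of norm at most $\sum_{k\ge0}\|e^{-2a_{[k]}}\|_R\le2e^{2\eta q}$, and $\|e^{-2a}\|_R\le e^{2\eta q}$. The contraction principle gives a solution of norm at most $Ce^{4\eta q}\|Z\|_R$. The inverse cocycle gives an invariant direction $(m',1)$ in the same way. Use these two vectors, normalized to determinant one, as the columns of $P$.
\end{proof}

We also use three classical results.
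\begin{itemize}
\item (Borel) Among any three consecutive convergents, one satisfies $q_m|\delta_m|<1/\sqrt5$.
\item (Herman \cite{H}) If $V$ is a non-constant real trigonometric polynomial with top Fourier coefficient $v$, then $L(S_V)\ge\log|v|$.
\item (Furman \cite{F}) For continuous $A$, $\limsup_n\sup_x\frac1n\log\|A^n(x)\|\le L(A)$. Hence, given $\e>0$, the bound $\|F^n\|\le e^{n(L(A)+\e)}$ holds for all $n\ge n(\e)$ and all real or complex $F$ uniformly close to $A$.
\end{itemize}

\section{The construction of $V_n$ for $s>2$}

Choose $\e>0$ and $\nu$ with $(1+3\e)/(s-\nu)<1-2\e$. Put
$$\ell_n=\frac1{n^2q_n},\qquad I_n=[-\ell_n,\ell_n],\qquad R_n=q_n^{-1-\e},\qquad R_n'=q_n^{-1-3\e},$$
$$\mathcal E=\begin{pmatrix}0&0\\-1&0\end{pmatrix},\qquad \cN=\begin{pmatrix}1&1\\-1&-1\end{pmatrix}.$$
Note that $S_{V+v}=S_V(I+v\mathcal E)$ and $n\le C\log q_n$. Let $n_0$ be large.

\begin{Proposition}\label{P3}
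For $n>n_0$ there are potentials $V_n\in G^s_1$, continuous maps $B_n:\T\to SL(2,\R)$, functions $a_n$ on $\T$ and functions $\gamma_n>0$ on $I_n$ with the following properties.
\begin{enumerate}
\item $B_n(x+\omega)^{-1}S_{V_n}B_n(x)=D_{a_n}$, and $\|(a_n)_{[k]}-k\|_{R_n}\le\eta_n(k+q_n)$ for all $k\ge1$, where $\eta_n=C\sum_{n_0\le i<n}i^{-2}\le10^{-4}$.
\item $B_n^{-1}\mathcal EB_n=\gamma_n^{-1}\cN$ on $I_n$, and $\|\gamma_n\|_{R_n}\le\exp(-q_n^{1-\e})$.
\item $\|V_{n+1}-V_n\|_s\le\exp(-q_n^{1-\e}/2)$.
\end{enumerate}
\end{Proposition}

Thus, if $t$ is supported in $I_n$, then $B_n$ conjugates $S_{V_n+\gamma_nt}$ to $D_{a_n}(I+t\cN)$. The matrix $I+t\cN$ preserves the sum of the two coordinates of a vector, and adds $t$ times this sum to the first coordinate.

\subsection{An exact solution along a passage}

Assume property 1 at step $n$, and write $a=a_n$. Let $q=q_m$ and $\delta=\delta_m>0$ satisfy
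\begin{equation}\label{range}
q_n\le q\le10n^2q_n,\qquad \delta\le\ell_n/2,\qquad q\delta<1/\sqrt5 .
\end{equation}
Put $r=1/(n^4q_n)$ and $J=[-2r,2r+\delta]\subset I_n$, so that $q|J|<0.45$. By \eqref{clock}, the visits of an orbit to $J$ fall into \emph{passages} $x,x+\delta,x+2\delta,\dots$, whose points are $q$ steps apart. Points of different passages are at least $(1-q|J|)/\delta$ steps apart.

Let $b=a_{[q]}$, so that $\|b-q\|_{R_n}\le2\eta_nq$. Let $w=\vartheta b$, where the monotone cutoff $\vartheta$ equals $1$ for $x\le-2r$, $0$ on $[-r,r]$, and $-1$ for $x\ge2r$. Define a smooth $f>0$ on $J$ by
$$f=1\ \text{ on }[-r,r+\delta],\qquad f(x+\delta)=e^{w(x)}f(x).$$
With $b_-=b(\cdot-\delta)$ and $w_-=w(\cdot-\delta)$, set
$$t^0=\frac{e^w-e^{-b}}{2\sinh b}-\frac{e^{b_-}-e^{-w_-}}{2\sinh b_-}.$$

\begin{Lemma}\label{well}
The function $t^0$ is supported in $J$, and
$$\|t^0\|_{R_n}\le e^{Cq},\qquad [w]_{R_n'}\le Cn^2q_n^{1-2\e},\qquad \|t^0\|_{R_n'}\le\exp(Cn^2q_n^{1-2\e}).$$
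Along each passage, $D_a(I+t^0\cN)$ has a solution $\Psi$ with $\Psi_1+\Psi_2=f$ on $J$, which enters along $e_1$ and leaves along $e_2$.
\end{Lemma}
\begin{proof}
Both fractions in $t^0$ equal $1$ for $x\le-2r$, and both equal $0$ for $x\ge2r+\delta$. The estimates follow from $|w|\le b$ and the rules of Section 2. Indeed $\|w\|_{R_n}\le Cq$, while $[b]_{R_n'}\le q\,q_n^{-2\e}$ and $[\vartheta]_{R_n'}\le Cn^4q_n^{-3\e}$.

Let $\Psi_1/f$ be the second fraction, and let $\Psi_2=f-\Psi_1$. After we apply $I+t^0\cN$, the first coordinate is $f$ times the first fraction. Multiplying the resulting vector by $\diag(e^b,e^{-b})$ gives exactly $\Psi(x+\delta)$. At the first point of a passage the second fraction is $1$, and at the last point the first fraction is $0$.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}

At $n=n_0$ take $V=2\cosh1$, $a=1$, $\gamma=2\sinh1$ and a suitable constant $B$. Properties 1 and 2 hold, except for the smallness of $\gamma$. That smallness is used only to prove property 3, which is not claimed for $n=n_0$.

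We pass from $n$ to $n+1$. Norms are taken at radius $R_{n+1}$ unless stated otherwise. Put
$$q'=\begin{cases}q_n&\text{if }q_{n+1}^{1-\e}\le q_n/n^2\quad\text{(Case 1)},\\ q_{n+1}&\text{otherwise}\quad\text{(Case 2)},\end{cases}$$
and let $M=4q'/n^2$, $T=q'/100$ and $I'=(1+1/n)I_{n+1}\subset I_n$. In both cases $M/4\ge q_{n+1}^{1-\e}$. We shall take $V_{n+1}=V_n+\gamma_nt$.

\medskip\noindent{\it A clock.}
In Case 1, let $U$ be the disjoint union of the intervals $I_n+k\omega$, $|k|<3T$, and let $\Theta=k$ on $I_n+k\omega$. In Case 2 we have $q_{n+1}\ge q_n^{1+\e}$, so \eqref{range} holds for $m=n$, with $\delta\ll r$. Here let $\Theta(x)$ be the representative of $qx$ mod $1$ nearest to $0$, divided by $\delta$, and let $U=\{|\Theta|<3T\}$.

In both cases an orbit crosses $U$ in runs, along which $\Theta$ increases by $1$ at each step. Different runs start at least $q'/2$ steps apart. The support of $t$ will lie in $\{|\Theta|\le T/100\}$.

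Given $t$, define vector fields $u^\mp$ on $U$ by
$$D_a(I+t\cN)u^\mp(x)=e^{\pm a(x)}u^\mp(x+\omega),$$
with $u^-=e_1$ at the start of a run and $u^+=e_2$ at its end. The function $W=\det(u^-,u^+)$ is constant along runs. Let $f^\pm$ be the sum of the coordinates of $u^\pm$. We choose $t$ so that
\begin{equation}\label{goal}
\begin{gathered}
\|t\|,\ \|u^\pm\|\le e^{CM}\ \text{ on }\operatorname{supp}t,\qquad \|\log W\|\le CM\ \text{ on }U,\\
\|\log f^\pm\|\le M/10\ \text{ and }\ \|\log W+M\|\le1\ \text{ on }I'.
\end{gathered}
\end{equation}

\medskip\noindent{\it The choice of $t$ in Case 1.}
Let $t=e^{-M\chi}-1$, where $\chi=1$ on $I'$ and $\chi$ is supported in the interior of $I_n$. On $I_n$ we have $u^-=e_1$, $u^+=(-t,1+t)$, $f^\pm=1$ and $W=e^{-M\chi}$. This gives \eqref{goal}. Also $\|t\|_{R_n'}\le\exp(q_n^{1-2\e})$, so property 3 follows from property 2 and \eqref{conv}.

\medskip\noindent{\it The choice of $t$ in Case 2.}
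First consider $t^0$, and mark the corresponding objects with the index $0$. By Lemma \ref{well}, both $u_0^\pm$ are multiples of $\Psi$. Hence $W_0=0$ and
$$f_0^\mp(x+\delta)=e^{w\mp b}f_0^\mp(x),$$
with $f_0^-=1$ at the first point of a passage and $f_0^+=1$ at the last. A passage has $O(r/\delta)$ points, and $qr/\delta=O(M/n^2)$. So $\|\log f_0^\pm\|=O(M/n^2)$, and the transfer matrices between points of one passage have norm $e^{O(M/n^2)}$.

Let $\chi$ be a cutoff supported in $[-\delta,\delta]$ with $\sum_j\chi(x+j\delta)=1$, and set
$$t=t^0+t^1,\qquad t^1=e^{-M}\chi/(f_0^-f_0^+).$$
The term $t^1$ acts at no more than two points of a passage. Its first-order contribution to $W$ is $\sum t^1f_0^-f_0^+=e^{-M}$. Therefore
$$W=e^{-M}(1+O(e^{-M/2})),\qquad f^\pm=f_0^\pm(1+O(e^{-M/2})),$$
and \eqref{goal} holds. Property 3 follows from \eqref{conv}, applied to $\gamma_nt^0$ at radius $R_n'$ and to $\gamma_nt^1$ at radius $R_{n+1}$.

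\medskip\noindent{\it The new frame.}
Let $\zeta$ be a cutoff equal to $1$ on $[-T,T]$ and to $0$ outside $[-2T,2T]$. Multiply the second coordinate of $u^-$ and the first coordinate of $u^+$ by $\zeta(\Theta)$, and call the results $\hat u^\mp$. Let $\varphi=\chi_T(\Theta)\log W$, where $\chi_T$ is a step function on $[-T,T]$. These functions of $\Theta$ have bounded norms. Put
$$F=\big(e^{-\varphi}\hat u^-,\ e^{\varphi}W^{-1}\hat u^+\big).$$
After the support of $t$ we have $u^-=(W,*)$ and $u^+=e_2$. Before it we have $u^-=e_1$ and $u^+=(*,W)$. So $\det F=1$, and $F$ extends smoothly by the identity outside $U$. We get
$$F(x+\omega)^{-1}D_a(I+t\cN)F(x)=D_{a'}(I+Z),$$
where $a'=a+(\chi_T(\Theta+1)-\chi_T(\Theta))\log W$ on $U$, and $a'=a$ elsewhere.

The error $Z$ comes only from the cutoff $\zeta$. The coordinates that are cut off have been contracted for at least $0.9T$ steps, so by property 1 and \eqref{goal} their norms are at most $e^{-1.7T}$. Hence $\|Z\|\le e^{-T}$. Each run, complete or not, changes a Birkhoff sum by $O(M)$ in norm, so
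$$\|(a'-a)_{[k]}\|\le Cn^{-2}(k+q').$$
Lemma \ref{diag} now gives a diagonalizing map $P=I+O(e^{-q'/200})$.

On $I'$, direct multiplication gives
$$F^{-1}\cN F=\frac{f^-f^+}{W}\begin{pmatrix}1&e^\psi\\-e^{-\psi}&-1\end{pmatrix},\qquad \|\psi\|\le CM.$$
Conjugation by $P$ multiplies each entry by $1+o(1)$ in norm and keeps the matrix nilpotent. So it preserves this form, with a slightly changed prefactor and $\psi$. Finally conjugate by $D_{\chi\psi/2}$, where now $\chi=1$ on $I_{n+1}$ and $\chi$ is supported in $I'$. This removes $\psi$ on $I_{n+1}$, and changes the Birkhoff sums by $O(M)$.

Thus $B_{n+1}=B_nFPD_{\chi\psi/2}$ satisfies property 1. It satisfies property 2 with
$$\gamma_{n+1}=(1+o(1))\,\gamma_nW/(f^-f^+),\qquad \|\gamma_{n+1}\|\le e^{-M/4}.\eqno\Box$$

\medskip
By property 3, $V_n$ converges in $G^s_1$ to some $V$. Since $L(S_{V_n})=\int a_n\ge1-\eta_n$, upper semi-continuity gives $L(S_V)\ge1/2$.

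\section{The construction of $\tilde V_n$ for $s>2$}

The next proposition completes the proof of Theorem \ref{T1} for $s>2$.

\begin{Proposition}
There are $\tilde V_n$ with $\|\tilde V_n-V_n\|_s\to0$ and $L(S_{\tilde V_n})=0$.
\end{Proposition}
\begin{proof}
Let $m_1\ge n$ be the first index with $|\delta_{m_1}|\le\ell_n/2$. Then $q_{m_1}\le2n^2q_n$. By Borel's theorem, there is a first $m\in\{m_1,m_1+1,m_1+2\}$ with $q_m|\delta_m|<1/\sqrt5$. At an index $i$ where this inequality fails, $q_{i+1}\le\sqrt5\,q_i$. So \eqref{range} holds for $m$.

Take $f$ and $t^0$ from Lemma \ref{well}, and put $g=t^0f$. Define a continuous vector field $v$ on $\T$ by
$$v_1(x)=-\sum_{k\ge0}e^{-a_{[k]}(x)}g(x+k\omega),\qquad v_2(x)=-\sum_{k\ge1}e^{-a_{[k]}(x-k\omega)}g(x-k\omega).$$
It satisfies
\begin{equation}\label{src}
v(x+\omega)=D_a\big(v(x)+g(x)(1,-1)^T\big).
\end{equation}
Let $x\in J$. The terms coming from the passage of $x$ add up to $\Psi(x)$, because $\Psi$ satisfies \eqref{src} along the passage, enters along $e_1$ and leaves along $e_2$. All other nonzero terms have $k\ge0.55/\delta$.

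We estimate at radius $R_n'$. The function $\log f$ is a sum of at most $r/\delta+1$ translates of $\pm w$. Hence
$$-0.45/\delta\le-(r/\delta+1)(1+2\eta_n)q\le\log f\le0,\qquad [\log f]_{R_n'}=o(1/\delta).$$
It follows that $\|1/f\|_{R_n'}\le e^{0.46/\delta}$ and $\|g\|_{R_n'}\le e^{o(1/\delta)}$. By property 1, the terms from other passages have total norm at most $e^{-0.54/\delta}$. Therefore
$$\|(v_1+v_2)/f-1\|_{R_n'}\le e^{-0.07/\delta}\quad\text{on }J.$$

Set $\tilde t=g/(v_1+v_2)$ on $J$, $\tilde t=0$ elsewhere, and $\tilde V_n=V_n+\gamma_n\tilde t$. Then $\|\tilde t\|_{R_n'}\le2\|t^0\|_{R_n'}$, so $\|\tilde V_n-V_n\|_s\to0$ by \eqref{conv}.

Equation \eqref{src} now reads $v(x+\omega)=D_a(I+\tilde t\cN)v(x)$. Since $v\ne0$ on $J$ and every orbit meets $J$, $v$ vanishes nowhere. So the cocycle is continuously conjugate to a unipotent one, and its exponent is zero.
\end{proof}

\section{The proof of Theorem \ref{T1} for $s<2$}

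\subsection{Renormalization}

Fix a level $n$ and write $(q,Q,\delta,\delta')=(q_n,q_{n+1},\delta_n,\delta_{n+1})$. Let $J$ be an interval with $10|\delta|\le|J|\le1/(10q)$. A map $B:J\to GL(2,\R)$ with $|\det B|=1$ is called \emph{normalizing} for $A$ if $A^q(x)B(x)=B(x+\delta)$ whenever $x,x+\delta\in J$. Then
$$\cA(x)=B(x+\delta')^{-1}A^Q(x)B(x)$$
is $\delta$-periodic. We call it the \emph{renormalization}, and view it as a cocycle over the rotation by $\delta'$ on $\R/\delta\Z$. If $x$ and $x+i\delta'+j\delta$ lie in $J$, then
\begin{equation}\label{ren}
A^{iQ+jq}(x)=B(x+i\delta'+j\delta)\,\cA^i(x)B(x)^{-1}.
\end{equation}
Here $iQ+jq=(i+O(1))/|\delta|$ by \eqref{clock}. Hence $L(A)=|\delta|L(\cA)$.

\begin{Lemma}\label{real}
Let $J=[-3R,3R]$ with $R\ge10\delta>0$, and let $\chi$ be a step function on $[-R,R]$. Let $Z$ be $\delta$-periodic with values in $sl(2,\R)$, and put
$$\tilde A=A\,B\,e^{(\chi(x)-\chi(x-\delta))Z}B^{-1}\ \text{ on }J,\qquad \tilde A=A\ \text{ elsewhere}.$$
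Then $\tilde B=Be^{\chi(x-\delta)Z}$ is normalizing for $\tilde A$, and the renormalization is $\cA e^Z$.
\end{Lemma}
\begin{proof}
For $x\in J$ and $0<k<q$, the point $x+k\omega$ is not in $J$. This gives the first claim. Now take $x\in J$ with $x>2R$, and $j$ such that $x+\delta'-j\delta\in[-3R,-2R)$. By \eqref{clock}, the orbit of $x$ avoids $[-2R,2R]$ up to time $Q-jq$. So $\tilde A^{Q-jq}(x)=A^{Q-jq}(x)$. We have $\tilde B=Be^Z$ at the starting point and $\tilde B=B$ at the endpoint, and \eqref{ren} finishes the proof.
\end{proof}

The following proposition is proved in the Appendix.

\begin{Proposition}\label{model}
Let $0<\e<1/100$, $1<\nu<\frac{1-12\e}{1-13\e}$ and $c_1>0$, and put $K_0=\lceil600/\e\rceil$. Let $k_0$ be an even integer, large in terms of $\e,\nu,c_1$, and let $\lambda\ge k_0^{1+c_1}$. Suppose that the irrational $\omega\in(0,1)$ has an index $m\ge0$ with
\begin{equation}\label{bad}
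k_0\log q_{m+1}\ge\lambda q_m/400 .
\end{equation}
Take the smallest such $m$, and put $Q=q_{m+1}$ and $R=Q^{-12\e}/8$.

Then there is a real trigonometric polynomial $d$ of degree at most $K_0k_0$, with $\sup|d|\le2$ and $L(S_{e^\lambda d})\ge\lambda-K_0k_0$, which has the following property. At level $m$, the cocycle $S_{e^\lambda d}$ has a normalizing map $B$ on $[-Q^{-4\e},Q^{-4\e}]$ whose renormalization is $Me^{Y(x)}$, with $M$ constant and
$$\|B\|_R\le\exp(Q^{1-15\e}),\qquad \|Y\|_R+|\tr M|/\|M\|\le\exp(-Q^{1-13\e}).$$
\end{Proposition}

Note that \eqref{bad} implies
\begin{equation}\label{logs}
k_0,\ \lambda,\ q_m\le(\log Q)^C.
\end{equation}

\subsection{The induction}

Fix $\sigma(\omega)<\sigma'<\sigma''<s-1$. Choose $\e$ and $\nu$ as in Proposition \ref{model} so that $(1+\sigma'')/s$ and $13\e/(s-\nu)$ are both less than $1-15\e$.

Let $R=Q^{-13\e}$. We say that $A$ is \emph{normal at level $n$} if $q\le Q^\e$, and $A$ has a normalizing map $B$ on $[-3R,3R]$ with renormalization $Me^Y$, where $M$ is constant and
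$$\|B\|_R\le\exp(Q^{1-15\e}),\qquad \|Y\|_R+|\tr M|/\|M\|\le\exp(-Q^{1-14\e}).$$
We put $\Lambda=|\delta|\log\|M\|$.

\medskip\noindent{\it The first cocycle.}
Let $I$ be a closed interval centered at $0$ such that $I$, $I+\omega$, $I+2\omega$ are disjoint. Since $\sigma(\omega)<1$, there are arbitrarily large $n$ with $q\le Q^\e$; take one of them. Let $\phi$, $\phi_1$, $\phi_2$ be fixed non-negative bump functions on $\T$, supported in $I$, $(\frac14,\frac12)$, $(\frac12,\frac34)$ respectively.

Along an orbit, $qx$ moves around the circle in steps of $\delta$. Let $b_i(x)$ be $\phi(x)\phi_i(qx)$ divided by the sum of this function over the current crossing of $\operatorname{supp}\phi_i$. By minimality of the rotation, that sum is at least $cQ$, so $0\le b_i\le C/Q$. For a small fixed $\theta>0$, let $A_0$ be $D_{\theta Qb_1}$ times the rotation by the angle $\pi b_2/2$.

Then $A_0\in G^s_1$. It equals the identity outside $I$, and it is uniformly close to the identity if $\theta$ is small and $n$ is large. It is normal at level $n$, with $B$ the identity, $Y=0$, $\tr M=0$ and $\|M\|=e^{\theta Q}$. So $\theta/2\le\Lambda\le\theta$.

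\medskip\noindent{\it The inductive step.}
Suppose that $A_j$ is normal at a large level $n$, with $\theta/4\le\Lambda\le\theta$. Put
$$\lambda=\log\|M\|-Q^{1-14\e}\asymp Q,$$
and let $k_0$ be an even integer within $2$ of $Q^{\sigma''}$.

The trace of $M$ is negligible compared with $\|M\|$. So there is a nilpotent matrix $N$ of norm one with $|\tr(MN)|\ge c\|M\|$. For a real trigonometric polynomial $d$ of degree at most $K_0k_0$ with $\sup|d|\le2$, put
$$y(x)=\frac{e^\lambda d(-x/\delta)-\tr M}{\tr(MN)},\qquad e^Z=e^{-Y}(I+yN).$$
Let $A_j^d$ be the cocycle that Lemma \ref{real} gives for this $Z$. By Bernstein's inequality,
$$\|y\|_s\le C\exp\big(-Q^{1-14\e}+CQ^{(1+\sigma'')/s}\big).$$
Together with \eqref{conv}, this yields
\begin{equation}\label{small}
\|A_j^{-1}A_j^d-I\|_s\le\exp(-Q^{1-14\e}/2).
\end{equation}

The renormalization of $A_j^d$ is $M(I+yN)$, whose trace is $e^\lambda d(-x/\delta)$. Let $\xi$ be a unit vector spanning $\ker N$. In the basis $(-M\xi,\xi)$ the renormalization is a Schr\"odinger matrix. Hence there is a constant $P$, with $|\det P|=1$ and $\|P\|\le e^{CQ}$, such that for the normalizing map $\tilde BP$, and in the variable $-x/\delta$, the renormalization is exactly
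$$(\omega',S_{e^\lambda d}),\qquad \omega'=-\delta'/\delta\in(0,1).$$

Take first $d=0$. The resulting cocycle $\tilde A_j=A_j^0$ renormalizes to a constant rotation, so
$$L(\tilde A_j)=0.$$

Next we choose $d$ for $A_{j+1}$. The convergents of $\omega'$ have errors $\delta_i'=-\delta_{n+1+i}/\delta$ and denominators $q_i'$ with $Qq_i'\le q_{n+1+i}\le2Qq_i'$. By the definition of $\sigma(\omega)$, we have $\beta_{n+1}>Q^{-\sigma'}$. So for some $i\ge0$,
$$\log q'_{i+1}\ge q_i'Q^{1-\sigma'}-\log 2Q .$$
As $\sigma''>\sigma'$, this gives \eqref{bad} for $\omega'$. Take $d$ from Proposition \ref{model}, let $m$ be the index it provides, and put $A_{j+1}=A_j^d$.

By \eqref{ren}, the product of $\tilde BP$ with the normalizing map from the proposition is normalizing for $A_{j+1}$ at level $n+1+m$. Its renormalization is the one given by the proposition. By \eqref{logs}, $Q$ and $q_{n+1+m}$ are bounded by powers of $\log q'_{m+1}$. So the factor $\tilde BP$, whose norm at the new radius is at most $e^{CQ}$, and the rescaling by $\delta$ are absorbed by the slack in the exponents. Thus $A_{j+1}$ is normal at level $n+1+m$.

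Finally,
$$L(A_{j+1})=|\delta|L(S_{e^\lambda d})\ge\Lambda-CQ^{-14\e}-CQ^{\sigma''-1}.$$
The new value $\Lambda_+$ of $\Lambda$ satisfies $\Lambda_+\ge L(A_{j+1})-Q^{-1}$. Since $\|S_{e^\lambda d}\|\le e^{\lambda+1}$, it also satisfies $\Lambda_+\le|\delta|(\lambda+2)\le\Lambda$. The values of $Q$ grow faster than exponentially. So if the first level is large, the total loss is less than $\theta/4$, and the induction continues with $L(A_{j+1})\ge\theta/4$.

By \eqref{small}, $A_j$ and $\tilde A_j$ converge in $G^s_1$ to the same limit $A$. By upper semi-continuity, $L(A)\ge\theta/4$.

\subsection{Passing to Schr\"odinger cocycles}

We use a local argument from \cite{ABD}. Let $v_0=2\cos2\pi\omega\ne0$. The matrix $S_{v_0}$ is conjugate to a rotation by $\pm2\pi\omega$, so $S_{v_0}=B_0(x+\omega)B_0(x)^{-1}$ with $B_0$ analytic. Conjugate $A$ and $\tilde A_j$ by $B_0$. The new cocycles are uniformly close to $S_{v_0}$, and equal to it outside $I$.

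A matrix $(m_{ij})\in SL(2,\R)$ near $S_{v_0}^3$ equals $S_{v_3}S_{v_2}S_{v_1}$, where
$$v_2=-m_{22},\qquad v_1=(1+m_{21})/v_2,\qquad v_3=(1-m_{12})/v_2 .$$
Apply this to the product of three steps starting at $x\in I$. Give the potential the value $v_i$ at $x+(i-1)\omega$, and the value $v_0$ elsewhere. This does not change the Lyapunov exponent. The resulting potentials converge in $G^s_\rho$ for small $\rho$, since $1/v_2$ is then given by a Neumann series about its value at each point. Theorem \ref{T1} is proved. \hfill$\Box$

\section{The proof of Theorem \ref{T2}}

If $s<1+\sigma(\omega)$, then $\beta_n\le q_n^{1-s}$ infinitely often, so \eqref{cond} holds. For $s=2$, the quantity in \eqref{cond} is at most $2\sum_{i\ge0}2^{-i/2}\log(a_{n+i+1}+1)$, where the $a_i$ are the partial quotients. This is bounded if $\omega$ is of bounded type. Its integral against the Gauss measure is finite and independent of $n$, so Fatou's lemma gives \eqref{cond} almost everywhere.

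We use the Avalanche Principle \cite{GS} in the following form. Let $M_1,\dots,M_n\in SL(2,\mathbb C)$ satisfy $\|M_i\|\ge\mu\gg1$ and $\|M_{i+1}M_i\|\ge\mu^{-1/2}\|M_{i+1}\|\|M_i\|$. Then
$$\log\|M_n\cdots M_1\|=\sum_{i=1}^{n-1}\log\|M_{i+1}M_i\|-\sum_{i=2}^{n-1}\log\|M_i\|+O(n\mu^{-1/2}).$$
No bound on $n$ is needed. Indeed, in singular value coordinates each step preserves the cone $|v_2|\le|v_1|/\mu$, and multiplies $|v_1|$ by $(1+O(\mu^{-1/2}))\|M_{i+1}M_i\|/\|M_i\|$.

Fix $A\in G^s_\rho$. By upper semi-continuity we may assume that $L=L(A)>0$. It suffices to show that, for small $\e>0$, every $\tilde A$ close enough to $A$ has $L(\tilde A)\ge L-5\e$. The constants below do not depend on $\e$.

\medskip\noindent{\it Scales and approximants.}
Fix large constants $K$ and $b$, with $b^{s-1}\ge1000$. Let $Q_0$ be a denominator, large in terms of $\e$, from a subsequence along which the quantity in \eqref{cond} is bounded. Let $Q_{j+1}$ be the first denominator that is at least $bQ_j$, and let $N_j\in[KQ_j,2KQ_j)$ be a power of $2$. By \eqref{cond} and $s\le2$,
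\begin{equation}\label{gap}
\log(N_{j+1}/N_j)\le CQ_j/Q_0^{s-1}.
\end{equation}

The Fourier coefficients of $\tilde A$ are $O(e^{-c|k|^{1/s}})$. Truncate its Fourier series at order $(C_1N_j)^s$, and put $y_j=c_2N_j^{1-s}$, where $C_1$ is large and $c_2$ is then taken small. On $|\im z|\le8y_j$, the truncation and its derivative are uniformly bounded, and its determinant is $1+O(e^{-cC_1N_j})$. Divide by the square root of the determinant to get a holomorphic $SL(2,\mathbb C)$-valued map $F_j$, real on $\T$. We have $F_j\to\tilde A$ on $\T$, and
$$F_{j+1}-F_j=O(e^{-cC_1N_j})\quad\text{on }|\im z|\le8y_{j+1}.$$

For $|y|\le8y_j$, let $\lambda_j(y)$ and $\mu_j(y)$ be the means of $N^{-1}\log\|F_j^N(\cdot+iy)\|$ for $N=N_j$ and $N=2N_j$ respectively. Let $L_j(y)=L(F_j(\cdot+iy))$. These three functions are even and convex, and $L_j\le\mu_j\le\lambda_j$. By Furman's theorem, $\|F_j^N\|\le e^{N(L+\e)}$ on the strip for $N\ge N_0$. If $\tilde A$ is close enough to $A$, then $\mu_0(0)\ge L-\e$.

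Put $\kappa=\e/y_0\asymp\e Q_0^{s-1}$. We prove by induction that
\begin{equation}\label{Hj}
\mu_j(0)\ge L-5\e,\qquad \lambda_j',\ \mu_j'\le4\kappa\ \text{ on }[0,4y_j].
\end{equation}
For $j=0$, convexity gives this with $\kappa$ in place of $4\kappa$.

\medskip\noindent{\it Most horizontal lines are good.}
Assume \eqref{Hj}. Let $u=(2N_j)^{-1}\log\|F_j^{2N_j}\|$, and let $m$ be its Riesz measure on $|\im z|<4y_j$. Then $m$ has total mass at most $C\kappa$. The function $w=L+\e-u$ is non-negative, and its mean on each horizontal line is at most $6\e$.

Call $y\in[4y_{j+1},8y_{j+1}]$ \emph{good} if $u\ge0.99L$ on the whole line $\im z=y$. If $y$ is not good, take $z$ on this line with $u(z)<0.99L$. Since $|u(z+k\omega)-u(z)|\le Ck/N_j$ and $K$ is large, we have $w(z+k\omega)\ge L/200$ for $0\le k<Q_j$.

Let $R=\min\{y_j,1/(4Q_j)\}\ge c/Q_j$. The discs of radius $R$ about these $Q_j$ points are disjoint. By Jensen's formula, the value of $w$ at the center $z'$ of such a disc is at most its mean over the disc plus $\int\log^+(R/|z'-\zeta|)\,dm(\zeta)$. Summing over the discs,
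$$\frac{LQ_j}{200}\le\frac{C\e}R+\int\log^+\frac R{|y-\im\zeta|}\,dm(\zeta).$$
The first term on the right is $O(\e Q_j)$. The average of the second over $y\in[4y_{j+1},8y_{j+1}]$ is at most $C\kappa\log(y_j/y_{j+1})$, which is $O(\e Q_j)$ by \eqref{gap}. So the proportion of heights that are not good is $O(\e)$. Choose good heights $y<y'$ with $y'-y\ge y_{j+1}$.

\medskip\noindent{\it The next scale.}
On a good line, the Avalanche Principle applies to the blocks of length $N_j$ of both $F_j$ and $F_{j+1}$. Put $f_j=2\mu_j-\lambda_j$. At the heights $y$ and $y'$, up to errors $O(e^{-cN_j})$,
\begin{equation}\label{AP}
\begin{gathered}
L_j=L_{j+1}=f_j,\\
\lambda_{j+1}=f_j+\frac{2N_j}{N_{j+1}}(\lambda_j-\mu_j),\qquad \mu_{j+1}=f_j+\frac{N_j}{N_{j+1}}(\lambda_j-\mu_j).
\end{gathered}
\end{equation}
By \eqref{gap}, $\log(1/y_{j+1})=o(N_j)$. So these errors, even after division by $y_{j+1}$, have a sum over $j$ that tends to $0$ as $Q_0\to\infty$.

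Let $s_j$ be the difference quotient of $f_j$ between $y$ and $y'$. Then $s_0\le2\kappa$. For $j\ge1$, the numbers $s_j$ and $s_{j-1}$ are, up to the errors, difference quotients of the same convex function $L_j$, and $s_j$ is taken at lower heights. Hence $s_j\le\frac52\kappa$ for all $j$. Now \eqref{AP} and convexity give the slope bounds in \eqref{Hj} for $j+1$. They also give
$$L_{j+1}(0)\ge f_j(y)-24\kappa y_{j+1}-O(e^{-cN_j}).$$
Here $f_0(y)\ge L-3\e$, and $f_j(y)\ge L_j(0)-O(e^{-cN_j})$ for $j\ge1$. Since $24\kappa\sum_{j\ge1}y_j\le\e$, we obtain $\mu_{j+1}(0)\ge L_{j+1}(0)\ge L-5\e$. This closes the induction.

By upper semi-continuity, $L(\tilde A)\ge\limsup_jL_j(0)\ge L-5\e$. \hfill$\Box$

\appendix
\section{Appendix: the proof of Proposition \ref{model}}

Write $q=q_m$, $\delta=\delta_m>0$, $\delta'=\delta_{m+1}$ and $\tau=e^{-\lambda}$. Let $(K,k)=(K_0,k_0)$ if $q\ge8K_0$, and $(K,k)=(1,K_0k_0)$ otherwise. The symbol $o(1)$ refers to $k_0\to\infty$. Since $k=o(\lambda)$, factors $C^k$ are absorbed by any fixed power of $\tau$. We use \eqref{logs} freely.

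\subsection{Critical points and admissible boxes}

Let $T_0=0$, $T_K=q$ and $c_*=1/(200K_0^2)$. For $0<i<K$ we choose integers $T_i\in[\frac{iq}K,\frac{iq}K+\frac q{4K}]$ so that the points $c_i=T_i\omega$, $0\le i<K$, satisfy
\begin{equation}\label{sep}
\|c_i-c_j+N\omega\|_\T\ge\frac{c_*}{1+N^2}\qquad\Big(i\ne j,\ |N|\le\frac q{4K}\Big).
\end{equation}
This can be done one index at a time. The left side is at least $1/(2q)$ in any case, by \eqref{cf}. When the right side is larger than that, each pair $(j,N)$ excludes at most $6qc_*/(1+N^2)$ values of $T_i$. In total, fewer than $q/(8K)$ values are excluded.

Let $\cC=\{c_i\}+\Z$, $\rho(z)=\operatorname{dist}(z,\cC)$, and
$$d_0(z)=\prod_i\sin^k\pi(z-c_i).$$
On $|\im z|\le1$ we have $(2c'\rho)^k\le|d_0|\le(C\rho)^k$ for a constant $c'>0$. We look for $d=d_0+p$, where $p$ is a real trigonometric polynomial of degree at most $kK/2$. Its norm $\|p\|$ is the supremum on $|\im z|\le1$.

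Put $r_l=2^{-l}c_*/100$. Let $l_*$ be the first index with $r_l\le1/(20q)$, and let $r_*=r_{l_*}\asymp1/q$.

For $|\im z|\le r_0$, let $H(z)$ be the Jacobi matrix with diagonal entries $d(z+j\omega)$ and off-diagonal entries $-\tau$. Write $\rho_j=\rho(z+j\omega)$. The \emph{box} $(a,a')$ is the restriction of $H$ to $a<j<a'$. Its length is $N=a'-a$, and $G$ denotes its inverse.

Eliminating the interior of a box by a Schur complement has two effects. It subtracts the \emph{self-energies} $\tau^2G(a+1,a+1)$ and $\tau^2G(a'-1,a'-1)$ from the diagonal entries at $a$ and $a'$. It also couples $a$ to $a'$ by $-t$, where $t=\tau^N/\det H_{(a,a')}$ is the \emph{hopping}. For $N=1$ the self-energies are $0$ and $t=\tau$.

A box is \emph{$r$-admissible} if $\rho_j\ge r$ in its interior and $\rho_a,\rho_{a'}\le2r$. Cutting it at an interior site $j$ where $\rho_j$ is smallest gives two $\rho_j$-admissible boxes.

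\begin{Lemma}\label{sum}
Let $r_*/4\le r\le1$. Every $r$-admissible box satisfies
$$\tau^N\prod_{a<j<a'}(c'\rho_j)^{-k}\le e^{-\lambda/4}r^{10k}.$$
\end{Lemma}
\begin{proof}
Put $N_r=40k\lambda^{-1}\log(1/r)$. It suffices to show that $N\ge N_r$ and $k\sum_j\log(1/\rho_j)\le\lambda N/10$. Both are clear if $N_r\le1$.

If $N_r>1$, then $r$ is very small. So $q$ is large, $k=k_0$, and $N_r<q$. Let $q_i$ be the first denominator with $q_i\ge N_r$; then $1\le i\le m$. Since \eqref{bad} fails at $i-1$, we have $q_i\le r^{-1/10}\le q/(4K)$.

By \eqref{cf} and \eqref{sep}, among any $q_i$ consecutive sites at most one has $\rho_j<c_*/(4q_i^2)$. Both ends of the box have this property, so $N\ge q_i\ge N_r$. The phases of $q_i$ consecutive sites are $1/(2q_i)$-separated. So such a block of interior sites contributes at most $\log(1/r)+Cq_i$ to $\sum\log(1/\rho_j)$. The box is covered by at most $2N/q_i$ blocks, and therefore $k\sum_j\log(1/\rho_j)\le\lambda N/20+CkN$.
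\end{proof}

\subsection{Counterterms}

Let $f$ be holomorphic near $|\zeta|\le r\le r_0$ and real on the real axis. For $z$ at distance more than $r$ from $c_i+\Z$, put
$$\Pi_if(z)=\frac{d_0(z)}{2\pi\sqrt{-1}}\oint_{|\zeta|=r}\frac{f(\zeta)}{d_0(c_i+\zeta)}\,\pi\cot\pi(z-c_i-\zeta)\,d\zeta .$$
This is $d_0$ times the periodized principal part of $f/d_0$. It extends to a real trigonometric polynomial of degree at most $kK/2$, with $\|\Pi_if\|\le(C/r)^k\sup|f|$. We have $\Pi_if(c_i+\zeta)-f(\zeta)=O(\zeta^k)$, and $\Pi_if$ vanishes to order $k$ at the other points $c_j$.

The two \emph{reference boxes} at scale $l$ start at a site with phase $c_i+\zeta$, where $|\zeta|\le r_l$. They run forward and backward up to the first time $j\ne0$ with $\rho(c_i+j\omega)\le3r_l$. They are $2r_l$-admissible, and their lengths do not depend on $\zeta$. Let $\Sigma_{i,l}(\zeta)$ be the sum of their self-energies at the starting site. Put $\Sigma_{i,-1}=0$ and
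$$\Delta_{i,l}=\Sigma_{i,l}-\Sigma_{i,l-1},\qquad \Phi_l(p)=\sum_i\Pi_i\Delta_{i,l},\qquad e_l=e^{-\lambda/5}r_l^{9k}.$$
Define nested compact sets
$$\cK_{-1}=\{\|p\|\le4e_0\},\qquad \cK_l=\Big\{p\in\cK_{l-1}:\ \Big\|p-\sum_{l'\le l}\Phi_{l'}(p)\Big\|\le3e_l\Big\}.$$

\begin{Lemma}\label{msa}
Let $-1\le l\le l_*$ and $p\in\cK_l$. Consider an $r$-admissible box with $r_{l+1}<r\le1$, or with $r_*/4\le r\le1$ if $l=l_*$.
\begin{enumerate}
\item If the interior sites are eliminated in order of decreasing $\rho_j$, then the pivot at $j$ is $d_0(z+j\omega)(1+o(1))$. Moreover,
$$e^{-2\lambda N}\le|t|\le e^{-\lambda/4}r^{10k},\qquad |G(j,j')|\le4(c'r)^{-k}.$$
For real $z$, the box is positive definite and $t>0$.
\item Suppose that $0\le l'\le l$ and $r_{l'}/4\le r\le r_{l'}$, and that one end of the box has phase $c_i+\zeta$ with $|\zeta|\le r_{l'}$. Then the self-energy at this end is within $e^{-\lambda/4}r_{l'}^{10k}$ of that of the reference box at scale $l'$.
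\item If $l<l_*$, then $\Phi_{l+1}$ is well defined and continuous on $\cK_l$, and $\sup|\Delta_{i,l+1}|,\ \|\Phi_{l+1}\|\le e_{l+1}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We use induction on $l$ and, for fixed $l$, on the length of the box.

The pivot estimate implies the rest of (1). The determinant is the product of the pivots, so Lemma \ref{sum} gives the bounds on $t$. In the factorization $\mathsf L\mathsf D\mathsf L^T$, each column of $\mathsf L-I$ has at most two nonzero entries. Each is a hopping divided by a pivot, and so has modulus at most $1/4$. Thus $\|\mathsf L^{-1}\|_{\ell^1\to\ell^1}\le2$, which gives the bound on $G$.

For (2), the reference box is an initial segment of the given box, because the far end of the given box has $\rho\le2r_{l'}$. If the reference box ends earlier, at a site $j$, then the two self-energies differ by $t_{\rm ref}^2G(j,j)$. Now apply (1).

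It remains to estimate the last pivot, since the earlier ones are pivots of shorter boxes. It equals $d$ minus the self-energies of two shorter $\rho_j$-admissible boxes. If $\rho_j>r_0$, these self-energies are $O(\tau)$, and the estimate is clear.

Otherwise the phase is $c_i+\zeta$, with $r_{l'+1}<|\zeta|\le r_{l'}$ for some $l'\le l$, or with $r_*/4\le|\zeta|\le r_*$ and $l'=l_*$. By (2), the pivot is
$$d_0+\Big(p-\sum_{l''\le l'}\Phi_{l''}\Big)+\sum_{l''\le l'}(\Phi_{l''}-\Delta_{i,l''})+O(e_{l'}).$$
The first bracket is at most $3e_{l'}$. By the Schwarz lemma,
\begin{equation}\label{schwarz}
|\Phi_{l''}(c_i+\zeta)-\Delta_{i,l''}(\zeta)|\le2e_{l''}(|\zeta|/r_{l''})^k .
\end{equation}
So the pivot is $d_0+O(e^{-\lambda/6}|\zeta|^k)=d_0(1+o(1))$.

For (3), the reference boxes at scale $l+1$ are $2r_{l+1}$-admissible, so (1) applies to them. The bounds follow from (2) with $l'=l$ if $l\ge0$, and from the bound on $G$ if $l=-1$.
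\end{proof}

At scale $l_*$, by \eqref{cf}, the reference boxes are the boxes $(T_i,T_{i+1})$ and their translates by multiples of $q$. Let $t_i(\zeta)$ and $t_{i-1}(\zeta)$ be the forward and backward hoppings from the phase $c_i+\zeta$; thus $t_{-1}(\zeta)=t_{K-1}(\zeta-\delta)$. Put
$$t_*=\min_{0\le i<K}t_i(0),\qquad h=Q^{-4\e},\qquad E_1=h^6/1000,\qquad j_0=\lceil h/\delta\rceil .$$
For $p\in\cK_{l_*}$ and $E\in[0,E_1]$, define
$$\Phi_*(p,E)=\sum_i\Pi_i\big[t_i+t_{i-1}+t_*(\zeta^6-E)\big].$$
Then $\|\Phi_*\|\le e_{l_*}$. By the Tietze theorem, extend all the $\Phi_l$ and $\Phi_*$ continuously to $p\in\cK_{-1}$, keeping their bounds.

Let $E_{\min}(p)$ be the lowest eigenvalue of the box $(-Q+j_0q,\,Q-j_0q)$ at $z=0$. Brouwer's theorem gives a fixed point of the self-map of $\cK_{-1}\times[0,E_1]$ defined by
$$(p,E)\mapsto\Big(\sum_{l\le l_*}\Phi_l(p)+\Phi_*(p,E),\ \ \text{the point of }[0,E_1]\text{ nearest to }E+E_{\min}(p)\Big).$$
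We fix this pair $(p,E)$. The tails of the sum are at most $3e_l$, so induction on $l$ shows that $p\in\cK_{l_*}$. Hence the extensions play no role. Herman's bound gives $L(S_{e^\lambda d})\ge\lambda-K_0k_0$.

By \eqref{schwarz} and its analogue for $\Phi_*$, on $|\zeta|\le r_*$ we have
\begin{equation}\label{Pi}
P_i(\zeta):=d(c_i+\zeta)-\Sigma_{i,l_*}-t_i-t_{i-1}=t_*(\zeta^6-E)+d_0(c_i+\zeta)(1+o(1)).
\end{equation}

The functions $t_i$ have no zeros on this disc, and $|\log|t_i||\le2\lambda q$. So $(\log t_i)'=Q^{o(1)}$ on $|\zeta|\le3r_*/4$. Also $t_*\ge e^{-3\lambda q/K}\ge h^{k/2}$, by \eqref{bad} and the choice of $K_0$. Therefore
\begin{equation}\label{ti}
\begin{aligned}
&\re t_i(\zeta)>0&&\text{for }|\re\zeta|\le2r_*/3,\ |\im\zeta|\le h,\\
&t_i(\zeta)=t_i(0)(1+o(1)),\quad d_0(c_i+\zeta)=o(t_*h^6)&&\text{for }|\zeta|\le10h .
\end{aligned}
\end{equation}

\subsection{The long box}

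Put $\Omega=Q^{1-15\e}$, $j_1=\lfloor r_*/(2\delta)\rfloor$, and $h'=h/(Ck)$ with $C$ large. For $|z|\le h'$, consider the \emph{long box} $(j_0q,\,Q-j_0q)$.

Its middle part $(j_1q,\,Q-j_1q)$ is $r_*/3$-admissible, by \eqref{clock}. Eliminate the interior of the middle part. In the two remaining parts, eliminate all sites except those of the forms $T_i+jq$ and $Q+T_i-jq$. The surviving sites have phases $c_i+\zeta$ with $h/2\le|\re\zeta|\le2r_*/3$.

By Lemma \ref{msa}, the Schur complement has the quadratic form
\begin{equation}\label{form}
\sum t_i|F_{\rm next}-F|^2+\sum P_i|F|^2
\end{equation}
plus a remainder. The first sum runs over the links other than the middle part. The remainder involves only the two ends of the middle part. It consists of diagonal terms $t_i|F|^2$ and of terms of size $O(e_{l_*})$.

At the surviving sites, \eqref{Pi} and the choice of $h'$ give
$$\re P_i\ge ct_*h^6+|d_0|/2 .$$
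At the ends of the middle part, this dominates $e_{l_*}$. By \eqref{ti}, the real part of the whole form is at least $ct_*h^6\sum|F|^2$. So the long box is invertible for $|z|\le h'$, and it is positive definite for real $z$. As in Lemma \ref{msa}, the entries of its inverse are at most $\exp(Q^{o(1)})$.

Let $\cD(z)$ be the determinant of $e^\lambda H$ on the long box. By Cramer's rule, the transfer matrix across its interior is
\begin{equation}\label{rank}
\mathcal T(z)=\cD\binom1{g'}(1,\,-g)+\cD^{-1}\binom01(0,\,1),
\end{equation}
where $g$, $g'$ and $1/\cD$ are corner entries of the inverse of $e^\lambda H$. They are holomorphic and bounded by $e^\Omega$.

\begin{Lemma}\label{zero}
$E_{\min}(p)=0$.
\end{Lemma}
\begin{proof}
The box defining $E_{\min}$ consists of two long boxes, at $z=-\delta'$ and $z=0$, and the sites between them. The same elimination applies to it and gives the form \eqref{form}.

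If $E=0$, then all $P_i\ge0$ and the form is positive definite. So $E_{\min}>0$, and $(p,E)$ is not a fixed point.

If $E=E_1$, then $P_i\le-t_*E_1/2$ for $|\zeta|\le h/10$. Take a tent-shaped $F$ of height one on this range, whose value changes only across the links with $t_i(0)=t_*$. The form is then at most $Ct_*\delta/h-ct_*h^7/\delta<0$. So $E_{\min}<0$, and again $(p,E)$ is not a fixed point.

Hence $0<E<E_1$, which forces $E_{\min}=0$.
\end{proof}

\subsection{The renormalization}

Write $S=S_{e^\lambda d}$, and let $\psi$ solve $H(z)\psi=0$, where $|z|\le10h$. Let $F_i=\psi_{T_i}$ and $F_{-1}=\psi_{T_{K-1}-q}$, and put $J_i=t_i(F_{i+1}-F_i)/(t_*h^3)$. The equation on these sites becomes
$$J_i=J_{i-1}+\frac{P_i}{t_*h^3}F_i,\qquad F_{i+1}=F_i+h^3\frac{t_*}{t_i}J_i .$$
By \eqref{Pi} and \eqref{ti}, both coefficients are $O(h^3)$.

We have $\tau\psi_{-1}=\Sigma^-F_0+t_{-1}F_{-1}$, where $\Sigma^-$ is the backward self-energy. So the change of variables $(\psi_0,\psi_{-1})\mapsto(F_0,J_{-1})$ is holomorphic in $z$ and has constant determinant. Rescale it to a matrix $X(z)$ with $|\det X|=1$. Then $\|X\|\le\exp(Q^{o(1)})$, and
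$$U(z):=X(z+\delta)S^q(z)X(z)^{-1}=I+O(h^3).$$
Let $\hat U=\exp(\chi\log U)$, where $\chi$ is a step function on $[-5h,-4h]$. For real $|x|\le4h$, the finite product
$$B(x)=X(x)^{-1}\hat U(x-\delta)\hat U(x-2\delta)\cdots$$
is normalizing, and $\|B\|_h\le\exp(Ch^4Q)\le e^{\Omega/2}$.

Let $\cA$ be the renormalization. By \eqref{ren},
$$\cA(x)=B(x+\delta'-j_0\delta)^{-1}\,\mathcal T(x)\,S(x+j_0\delta)\,B(x+j_0\delta).$$
By \eqref{rank}, for $|x|\le h'/2$ we have $\cA=\cD\mathcal M$, where
$$\|\mathcal M\|_{h'/4}\le e^{C\Omega},\qquad \|\mathcal M(x)\|\ge e^{-C\Omega}.$$
Since $\cA$ is $\delta$-periodic, $|\log\cD(j\delta)-\log\cD(0)|\le C\Omega$ whenever $|j\delta|\le h'/2$.

On the disc $|z|\le h'$ we have $|\log|\cD||\le C\lambda Q$. So $|(\log\cD)''|\le C\lambda Q/h'^2$ on the disc of half the radius. Taking $j\delta\asymp h^3$ in the previous estimate bounds $(\log\cD)'(0)$, and we obtain
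\begin{equation}\label{D}
|\log\cD(z)-\log\cD(0)|\le C\big(\Omega+\lambda Qh^6/h'^2\big)\le C\Omega\qquad(|z|\le3h^3).
\end{equation}

Put $M=\cA(0)$. Then $\|\cA\|_{h^3}\le e^{C\Omega}\|M\|$. By the choice of $\nu$, $(h^3/\delta)^{1/\nu}\gg Q^{1-13\e}\gg\Omega$. So Lemma \ref{per} gives
\begin{equation}\label{flat}
\|\cA-M\|_R\le\exp(-3Q^{1-13\e})\|M\|,\qquad R=h^3/8 .
\end{equation}
Since $L(\cA)=L(S)/\delta$, it follows that $\|M\|\ge e^Q$.

\medskip\noindent{\it The trace.}
By Lemma \ref{zero}, the $(1,1)$ entry of $\mathcal T(0)\,\mathcal T_c\,\mathcal T(-\delta')$ vanishes. Here $\mathcal T_c$ is the transfer matrix across the sites between the two long boxes. By \eqref{ren}, its norm is at most $e^{C\Omega}$.

Insert \eqref{rank} into this product. The vanishing of the $(1,1)$ entry says exactly that the term containing $\cD(0)\cD(-\delta')$ is zero. By \eqref{D}, the other terms are at most $e^{C\Omega}$. Hence $\|\cA(0)\cA(-\delta')\|\le e^{C\Omega}$. Using \eqref{flat} and $M^2=(\tr M)M-I$, we get
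$$|\tr M|\le\exp(-2Q^{1-13\e})\|M\| .$$

\medskip\noindent{\it The form $Me^Y$.}
In the singular value coordinates of $M$, factor $\cA$ into lower unipotent, diagonal and upper unipotent matrices. By \eqref{flat}, this gives $\cA=e^{Y_2}Me^{Y_1}$, where the $Y_i$ are $\delta$-periodic and $\|Y_i\|_R\le\exp(-2Q^{1-13\e})$.

Replace $B(x)$ by $B(x)e^{Y_2(x-\delta')}$, which is still normalizing. The renormalization becomes
$$Me^{Y_1(x)}e^{Y_2(x-\delta')}=Me^{Y(x)},$$
and all the bounds of Proposition \ref{model} hold. \hfill$\Box$

\end{document}
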